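\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{propC}{Proposition C}
\newtheorem*{propD}{Proposition D}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\bz{\mathbf z}
\def\Var{\operatorname{Var}}
\def\osc{\operatorname{osc}}
\def\Cor{\operatorname{Cor}}
\def\cross{\operatorname{cr}}
\def\sgn{\operatorname{sgn}}
\newcommand{\step}[1]{\smallskip\noindent{\tiny$\square$} \textit{#1.}}

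\title{Arnold flows always mix in genus one\\ and generically do not mix in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine in which genera an Arnold flow can fail to be mixing. In genus one it cannot: a special flow with asymmetric logarithmic singularities is mixing above every irrational rotation. In every genus $g\ge2$, and with any positive number of saddle loops, a Baire generic Arnold flow is uniquely ergodic, is not mixing, and has purely singular spectrum. In particular there is a non-mixing example of genus two with a single loop, which answers a question of Fayad, Kanigowski and Zelada.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Mixing and non-mixing Arnold flows}

Let $M$ be a closed connected oriented surface with an area form $\omega$. A smooth closed $1$-form $\eta$ defines an area preserving flow, whose generator $X$ satisfies $\iota_X\omega=\eta$. We always assume that $\eta$ is Morse, so the fixed points are centers and non-degenerate saddles.

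The surface splits into finitely many integrable components, filled with closed orbits, and minimal components (see \cite{KOZ} for an account). On a minimal component the flow is a special flow above an interval exchange transformation (IET), under a roof with logarithmic singularities. A saddle loop on the boundary of the component produces a singularity whose coefficient is twice as large on one side as on the other.

\begin{definition}
A minimal component is an \emph{Arnold component} if the coefficients of the left-sided and of the right-sided singularities of its roof have different sums. The \emph{genus} of a component is that of its interior. A minimal component is \emph{regular of type $(g,k)$} if it has genus $g$, is bounded by $k$ disjoint saddle loops, each homologous to zero, and contains no other saddle connection.
\end{definition}

Regularity is the typical situation, since all other saddle connections impose linear relations on the periods of $\eta$, see \cite[\S2]{Rav}. The question whether Arnold components are mixing goes back to \cite{Arn}. The following is known.

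1) Sinai and Khanin \cite{SK} proved mixing above almost every rotation.

2) Kochergin weakened their arithmetic condition \cite{Ko03}. He reached every irrational rotation for \emph{strongly} asymmetric roofs \cite{Ko04a}, that is, when the singularities are all asymmetric in the same direction. For other roofs he treated some Liouville rotations, under conditions on the coefficients \cite{Ko04b,Ko04c}. To our knowledge the general case has remained open. It already arises on a torus with two loops of opposite orientations.

3) In higher genus, mixing holds for almost every IET, by Ulcigrai \cite{Ul07} for one singularity and by Ravotti \cite{Rav} in general.

4) Fayad, Kanigowski and Zelada \cite{FKZ} found the first Arnold component that is not mixing. It has genus two and four loops. Its saddles are placed on common separatrices and their coefficients are chosen by hand. They asked whether there is a genus two example with only one integrable and one minimal component.

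\medskip
We show that non-mixing is a generic phenomenon as soon as the genus is at least two, and that it never occurs in genus one. We call a minimal component uniquely ergodic if its IET is.

\begin{theorem}\label{thm:high}
Let $\eta_0$ have a regular component of type $(g,k)$, with $g\ge2$ and $k\ge1$. There are a $C^\infty$ neighborhood $\cV$ of $\eta_0$ in the space of closed $1$-forms and a dense $G_\delta$ set $\mathcal R\subset\cV$ with the following property. For $\eta\in\mathcal R$ the component persists as a regular component of type $(g,k)$, and
\begin{center}
\emph{it is uniquely ergodic, is not mixing, has purely singular spectrum,\\ and is spectrally disjoint from every mixing flow.}
\end{center}
The set $\mathcal R$ contains forms arbitrarily close to $\eta_0$ that coincide with $\eta_0$ near all fixed points. If $M$ and $\omega$ are real-analytic, the real-analytic elements of $\mathcal R$ are dense in $\cV$.
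\end{theorem}

\begin{theorem}\label{thm:one}
Every Arnold component of genus one is mixing.
\end{theorem}

\begin{corollary}\label{cor}
Let $g,k\ge1$. A non-mixing Arnold component of type $(g,k)$ exists if and only if $g\ge2$. In that case there is a uniquely ergodic one on the closed surface of genus $g$, whose complement consists of $k$ discs of closed orbits around centers.
\end{corollary}

The case $(g,k)=(2,1)$ answers the question of \cite{FKZ}.

\subsection{The global picture}

In genus one, symmetric logarithmic roofs never give mixing, by Kochergin \cite{Ko76,Ko07}. Together with Theorem \ref{thm:one}, this shows that mixing in genus one is decided by the coefficients alone, whatever the rotation number.

In higher genus, almost every flow with only simple saddles is non-mixing \cite{Ul11} and has singular spectrum \cite{CFKU,FKU}, although Chaika and Wright \cite{CW} built a mixing one. For Arnold components, measure and category give opposite answers: in the neighborhood $\cV$ almost every flow is mixing by \cite{Rav}, while the generic one is spectrally disjoint from all mixing flows. Our examples are weakly mixing by \cite{KOZ}, so their spectrum is singular continuous. The spectral type of almost every Arnold flow is an open problem, and according to \cite{FKU} it was not known in any special case.

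\subsection{The two mechanisms}

Mixing comes from shear, which is measured by the Birkhoff sums of the derivative of the roof. In higher genus we cancel the shear as follows. We approximate the foliation by one that splits along a slit into a torus of almost full area and a small remainder. We make the torus a single thin cylinder of closed orbits. Then we slide one loop across a narrow strip of the remainder. At one edge of the strip the cylinder feels only the left half of the singularity of the loop, and at the other edge only the right half. So the shear changes sign, and it vanishes in between.

The use of slits to unbalance the shear comes from \cite{CW}, and its use to compensate an asymmetric roof comes from \cite{FKZ}. The new point is that the position of the loop gives an exact cancellation for arbitrary coefficients, and on almost all of the space. A Baire argument then replaces the explicit construction.

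In genus one we split the shear into an ergodic and a resonant term, following Kochergin. Without strong asymmetry, the two terms may cancel on a set of positive measure. We show that the Birkhoff sums at time $t$ then look like a staircase with steps of height about $\log t$. Mixing at time $t$ can thus be deduced from mixing at suitable multiples of the step. This is an argument of Blum--Hanson type, in the spirit of the proof by Adams \cite{Ad} that staircase transformations are mixing.

Our method does not measure the exceptional set.

\begin{question}
What is the Hausdorff dimension of the set of periods for which an Arnold component of type $(g,k)$, $g\geq 2$, is not mixing?
\end{question}

\section{Special flows above circle exchanges}

\subsection{The main results for special flows}

We write $\T=\R/\Z$, $|A|$ for Lebesgue measure, $\{x\}$ for the fractional part, $\|x\|$ for the distance to $\Z$, and $L(x)=-\log\{x\}$. A \emph{circle exchange} is a right-continuous bijection $T$ of $\T$ that is a translation on each arc of a finite partition. A \emph{logarithmic roof} is a function $f=\ell+b$ with $\inf f>0$, where $b$ is right-continuous of bounded variation and
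\begin{equation}\label{eq:roof}
\ell(x)=\sum_{z\in\Sigma}\big(C_z^+L(x-z)+C_z^-L(z-x)\big).
\end{equation}
Here $\Sigma\subset\T$ is finite and $C_z^\pm\ge0$. We set
\[
\sigma_z=C_z^--C_z^+,\qquad \sigma=\sum_z\sigma_z,\qquad \Lambda=2\sum_z(C_z^++C_z^-).
\]

The special flow $(\varphi_t)$ acts on $X^f=\{(x,u):0\le u<f(x)\}$ and preserves Lebesgue measure $\mu$. Birkhoff sums are denoted by $S_jf$, $j\in\Z$. For $u\in\R$ we put $[x,u]=\varphi_u(x,0)$, so that $[x,u]=[T^jx,u-S_jf(x)]$.

A \emph{test function} is a real Lipschitz function on $\T\times\R$ with compact support in the interior of $X^f$. Test functions are dense in the real space $L^2(\mu)$. If $F$ is one, then
\begin{equation}\label{eq:unfold}
F[x,u]=\sum_{j\in\Z}F\big(T^jx,u-S_jf(x)\big).
\end{equation}
At most one term is non-zero, and its index satisfies $|j|\le 1+|u|/\inf f$.

Fix $g\ge2$, $k\ge1$ and $d=4g-4$. We call $T$ \emph{principal} if it has $d$ discontinuities $a_1=0,a_2,\dots,a_d$, and these split into \emph{pairs} $\{a,a'\}$ with $T(a-)=T(a'+)$ and $T(a'-)=T(a+)$. The translation surface
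\[
S(T)=\T\times[0,1]\big/(x,1)\sim(Tx,0)
\]
then has one cone point of angle $4\pi$ for each pair. So it lies in the principal stratum $\mathcal H=\mathcal H(1,\dots,1)$ of genus $g$. We use three parameter spaces.
\begin{itemize}
\item $\cE$ is the space of principal exchanges with a given cyclic order of the image arcs. Its coordinates are the lengths of the arcs and $T(0)$.
\item $\cP$ is the space of pairs $(T,\bz)$, where $T\in\cE$ and $\bz=(z_1,\dots,z_k)$ are distinct \emph{marked points}, different from the $a_i$. We take $\Sigma=\{a_i\}\cup\{z_j\}$.
\item $\cC$ is the space of vectors $C=(C_z^\pm)$ of positive coefficients such that $C_a^+=C_a^-=C_{a'}^+=C_{a'}^-$ for every pair $\{a,a'\}$.
\end{itemize}
A \emph{connection} is a relation $T^nz=z'$ with $n\ge1$ and $z,z'\in\Sigma$. A \emph{Rajchman measure} is a finite measure on $\R$ whose Fourier transform vanishes at infinity.

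\begin{thmA}
There is a $G_\delta$ set $\cG\subset\cP\times\cC$ with the following properties.
\begin{enumerate}
\item[(i)] If $(T,\bz,C)\in\cG$, then there is no connection and $T$ is minimal and uniquely ergodic. For every roof $f=\ell+b$ with these data, every spectral measure of the special flow is singular with respect to every Rajchman measure.
\item[(ii)] If $\cO\subset\cP$ is open and $C:\cO\to\cC$ is continuous, then $(T,\bz,C(T,\bz))\in\cG$ for a dense set of $(T,\bz)\in\cO$.
\end{enumerate}
\end{thmA}

Absolutely continuous measures are Rajchman, and so are the spectral measures of mean zero functions for a mixing flow. Hence (i) gives singular spectrum, spectral disjointness from mixing flows, and absence of mixing.

\begin{thmB}
The special flow above any irrational rotation and under any logarithmic roof with $\sigma\ne0$ is mixing.
\end{thmB}

\subsection{From special flows to smooth flows}

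We recall the standard representation, see \cite[\S7]{CF}, \cite{FU} and \cite[\S3]{Rav}. A minimal component contains a closed transversal $\Gamma$. Parametrize $\Gamma$ by $\eta$ and rescale it to length one. The return map is then a circle exchange. Passing a saddle with eigenvalues $\pm\chi$ at transverse distance $x$ takes time $\chi^{-1}\log(1/x)$ plus a function of bounded variation. So the return time is a logarithmic roof.

\begin{proof}[Proof of Theorem \ref{thm:one}]
The curve $\Gamma$ does not separate the component, so in genus one its complement is planar. Hence the return map preserves cyclic order, and it is a rotation. It is irrational by minimality, and Theorem B applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
By the Poincar\'e--Hopf formula the component has $2g-2$ interior saddles. The two incoming separatrices of such a saddle last meet $\Gamma$ at a pair of discontinuities, and the four coefficients there equal $\chi^{-1}$. The saddle of each boundary loop has one further incoming separatrix. It last meets $\Gamma$ at a point $z_j$ where $T$ is continuous, and the coefficients at $z_j$ are $\chi^{-1}$ and $2\chi^{-1}$, in some order.

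Loops homologous to zero persist under perturbation \cite[\S2.1]{Rav}, as do $\Gamma$ and the separatrix arcs joining it to the saddles. We obtain a continuous map $\Xi:\cV\to\cP\times\cC$ on a neighborhood $\cV$ of $\eta_0$. Put $\mathcal R=\Xi^{-1}\cG$. This is a $G_\delta$ set, and its elements have the stated properties by Theorem A(i). It remains to prove the density statements.

Before rescaling, the lengths of the $d+k$ arcs of $\Gamma\setminus\Sigma$ and the displacement $T(0)$ are the integrals of $\eta$ over $d+k+1$ paths $\gamma_e$ joining saddles. Collapse each boundary loop to a point. The paths cut the resulting closed surface into one polygon, so they form a basis of its homology relative to the saddles. Choose a dual basis of closed forms $\theta_e$, supported in the interior of the component and away from the saddles.

For $\eta\in\cV$, with $\cV$ small, consider $\eta_s=\eta+\sum s_e\theta_e$. The paths end at zeros of $\eta_s$, so the derivative of their integrals with respect to $s$ is the matrix $(\int_{\gamma_{e'}}\theta_e)$. This matrix is invertible, and remains so if the $\theta_e$ are replaced by nearby closed forms. Fixing $\int_\Gamma\eta_s$, we get a family through $\eta$ on which $(T,\bz)$ is a local coordinate and $C$ is a continuous function. By Theorem A(ii), this family meets $\mathcal R$ arbitrarily close to $\eta$.

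Thus $\mathcal R$ is dense. Taking $\eta=\eta_0$ gives forms equal to $\eta_0$ near the fixed points. Finally, closed analytic forms are dense among closed smooth forms, by the Hodge decomposition for an analytic metric. So in the analytic case we may take $\eta$ and the $\theta_e$ analytic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{thm:one} excludes $g=1$. For $g\ge2$, take a flow on the surface of genus $g$ with only simple saddles and no saddle connection. Insert $k$ loops of the same orientation around centers, in general position \cite[\S7]{CF}. This gives a regular Arnold component of type $(g,k)$. The discs and the condition $\sigma\neq0$ are stable, so Theorem \ref{thm:high} applies.
\end{proof}

\section{Criterion for absence of mixing}

\subsection{A spectral criterion}

The following criterion is due to Fr\k{a}czek and Lema\'nczyk \cite{FL} and to Chaika, Fr\k{a}czek, Kanigowski and Ulcigrai \cite{CFKU}; see also \cite{FKU}. We include the short proof.

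\begin{proposition}\label{prop:spec}
Let $T$ be an ergodic circle exchange and $f$ a logarithmic roof. Let $r_m\in\mathbb N$ and $t_m\to\infty$, and put $D_m=S_{r_m}f-t_m$. Assume that $T^{r_m}\to\mathrm{Id}$ in measure and that, for some $c,c'>0$,
\[
\limsup_{m\to\infty}\big|\{|D_m|>s\}\big|\le c'e^{-cs}\qquad\text{for all }s>0.
\]
Then every spectral measure of $(\varphi_t)$ is singular with respect to every Rajchman measure.
\end{proposition}

\begin{proof}
Along a subsequence, the law of $(x,D_m(x))$ converges to a probability measure on $\T\times\R$. The limit is invariant under $T\times\mathrm{Id}$, because $D_m\circ T-D_m=f\circ T^{r_m}-f\to0$ in measure and $T$ is continuous almost everywhere. By ergodicity it equals $\mathrm{Leb}\times\varrho$ for a probability measure $\varrho$ with exponential tails.

Let $F,G$ be test functions. Since $\varphi_{t_m}(x,u)=[T^{r_m}x,u-D_m(x)]$,
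\[
\langle F\circ\varphi_{t_m},G\rangle=\int_\T\Psi\big(x,T^{r_m}x,D_m(x)\big)\,dx,\qquad
\Psi(x,x',s)=\int F[x',u-s]\,G(x,u)\,du .
\]
The function $\Psi$ is bounded. By \eqref{eq:unfold} it is continuous at $(x,x,s)$ for all $x$ outside a countable set. Therefore
\[
\langle F\circ\varphi_{t_m},G\rangle\longrightarrow\int\langle F\circ\varphi_{-s},G\rangle\,d\varrho(s),
\]
and this extends to all $F,G\in L^2$. So for every spectral measure $\varsigma$, the functions $e^{it_m\xi}$ converge weakly in $L^2(\varsigma)$ to $\hat\varrho(\xi)=\int e^{-is\xi}d\varrho(s)$.

Suppose that a measure $\varsigma'$ is dominated both by $\varsigma$ and by a Rajchman measure. Every measure absolutely continuous with respect to a Rajchman measure is Rajchman. Hence $e^{it_m\xi}\to0$ weakly in $L^2(\varsigma')$, and $\hat\varrho=0$ almost everywhere for $\varsigma'$. But $\hat\varrho$ is real-analytic with $\hat\varrho(0)=1$, so it has only countably many zeros, while $\varsigma'$ has no atoms. Thus $\varsigma'=0$.
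\end{proof}

\subsection{An open condition on towers}

For $m\ge3$, let $\cG_m\subset\cP\times\cC$ be the set of data for which there exist $r\in\mathbb N$, $x_0\in\T$ and $0<w<1/m$ with $rw>1-1/m$ such that the closed arc
\[
I=\{x_0+\xi w:\ |\xi|\le\tfrac12-\tfrac1m\}
\]
satisfies the following two conditions.
\begin{enumerate}
\item[G1.] The sets $T^iI$, $0\le i<2r$, avoid $\Sigma$. The first $r$ of them are pairwise disjoint, and $\|T^rx_0-x_0\|<|I|$.
\item[G2.] For all $0\le i<r$ and $|\xi|\le\frac12-\frac1m$,
\[
\big|S_r\ell\big(T^i(x_0+\xi w)\big)-S_r\ell(x_0)\big|<1-\Lambda\log(1-2|\xi|).
\]
\end{enumerate}
For fixed $r,x_0,w$ these are strict inequalities on compact sets. So $\cG_m$ is open.

\begin{proposition}\label{prop:tower}
If $(T,\bz,C)\in\bigcap_{m\ge3}\cG_m$, then for every roof $f=\ell+b$ there are $r_m$ and $t_m$ as in Proposition \ref{prop:spec}.
\end{proposition}

\begin{proof}
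Take $r=r_m$, $x_0$, $w$ and $I$ from the definition of $\cG_m$. Put $t_m=S_rf(x_0)$ and $E_m=\bigcup_{i<r}T^iI$. Then $|E_m|\to1$ and $t_m\ge r\inf f\to\infty$.

By G1, each $T^i$ with $i\le r$ is a translation on the arc $I\cup T^rI$. Hence $T^r$ acts on all of $E_m$ as one translation by some $\delta$, with $|\delta|<|I|<1/m$. So $T^{r_m}\to\mathrm{Id}$ in measure.

For $x\in I$ and $i<r$,
\[
S_rb(T^ix)-S_rb(x_0)=\big(S_rb(x)-S_rb(x_0)\big)+\sum_{j<i}\big(b(T^jx+\delta)-b(T^jx)\big).
\]
Each of the two terms is a sum of increments of $b$ over disjoint arcs, so it is at most $\Var b$ in absolute value. Since $rw\le3$, condition G2 gives
\[
\big|\{x\in E_m:\ |S_rf(x)-t_m|>1+2\Var b+s\}\big|\le3e^{-s/\Lambda}.\qedhere
\]
\end{proof}

\section{Proof of Theorem A}

The main step is the following statement, which is proved in Section \ref{sec:C}.

\begin{propC}
Let $\cO\subset\cP$ be open and non-empty, let $C:\cO\to\cC$ be continuous, and let $m\ge3$. Then $(T,\bz,C(T,\bz))\in\cG_m$ for some $(T,\bz)\in\cO$.
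\end{propC}

Unique ergodicity comes from a classical genericity result.

\begin{lemma}\label{lem:ue}
There is a dense $G_\delta$ set $\mathcal U\subset\cP$ on which there is no connection and $T$ is minimal and uniquely ergodic.
\end{lemma}

\begin{proof}
A relation $T^nz=z'$ is an integer linear equation in the coordinates of $\cP$, in which $T(0)$ has coefficient $n\neq0$. So the parameters with a connection lie in countably many hypersurfaces.

If there is no connection, cutting the circle at $0$ turns $T$ into an IET of $d+1$ intervals that satisfies Keane's condition. Its permutation is irreducible and it is minimal \cite{Ke}. Near such a $T$ the $d+1$ lengths are coordinates on $\cE$. By Keane and Rauzy \cite{KR}, for each irreducible permutation the uniquely ergodic IETs form a residual set of length vectors.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $\cG=(\mathcal U\times\cC)\cap\bigcap_{m\ge3}\cG_m$. Item (i) follows from Lemma \ref{lem:ue} and Propositions \ref{prop:spec} and \ref{prop:tower}. For (ii), the set of $(T,\bz)\in\cO$ with $(T,\bz,C(T,\bz))\in\cG_m$ is open. It is dense by Proposition C, applied to the open subsets of $\cO$. We conclude by Baire's theorem.
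\end{proof}

\section{Construction of the towers. Proof of Proposition C}\label{sec:C}

\subsection{Non-minimal approximations}

We use that the stratum $\mathcal H$ is connected \cite{KZ}. We also use that the Teichm\"uller flow $g_t=\operatorname{diag}(e^t,e^{-t})$ on its unit area locus is ergodic for a finite invariant measure of full support \cite{Ma,Ve}.

\begin{lemma}\label{lem:slit}
Let $T_0\in\cE$ and $\varepsilon>0$. There exist $\rho>0$, exchanges $T_n\in\cE$ within $\varepsilon$ of $T_0$, and $T_n$-invariant partitions $\T=U_n\sqcup V_n$ into finite unions of arcs, such that:
\begin{enumerate}
\item[(a)] $0<|V_n|<\varepsilon$, and distinct points of $\partial U_n\cup\{a_1,\dots,a_d\}$ are at distance at least $\rho$.
\item[(b)] $U_n$ is tiled by $r_n$ arcs, called \emph{cells}, of a common length $w_n\to0$. The cells contain no $a_i$ in their interiors, and $T_n$ permutes them cyclically.
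\item[(c)] Exactly two of the $a_i$ belong to $\partial U_n$, and they form a pair. The set $U_n$ lies to the left of one of them and to the right of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Return maps of nearby surfaces}
A surface $S\in\mathcal H$ close to $S(T_0)$ is obtained from a polygonal annulus close to $\T\times[0,1]$, with the same pattern of gluings. Let $\Gamma$ be a closed geodesic in the middle of this annulus, parametrized by rescaled horizontal length. The return map of the vertical flow to $\Gamma$ is an exchange $T_S\in\cE$ that depends continuously on $S$, and the return times are close to $1$. Each incoming vertical separatrix crosses $\Gamma$, and its last crossing is one of the $a_i$.

\step{A vertical slit}
Let $Y$ be a flat torus and $Y'$ a translation surface of genus $g-1$ with simple zeros (a torus if $g=2$). Cut both along embedded segments with the same holonomy $v$, away from the zeros, and glue them crosswise. The result $Y\#Y'$ lies in $\mathcal H$. It has two new simple zeros, joined by two homologous saddle connections which separate $Y$ from $Y'$.

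Let $\mathcal S$ be the set of unit area surfaces that have such a decomposition with $\operatorname{area}(Y')<\varepsilon/2$ and $|\operatorname{Re}v|<\operatorname{Im}v$. It is non-empty. It is also open, because the two saddle connections persist on nearby surfaces and remain homologous (see \cite{EMZ}).

By ergodicity, almost every $S$ satisfies $g_tS\in\mathcal S$ for arbitrarily large $t$. For such $t$, the surface $S$ itself has a decomposition with the same areas, whose slit makes an angle less than $e^{-2t}$ with the vertical. After a small rotation we obtain a surface $S_\infty=Y\#Y'$, as close to $S(T_0)$ as we wish, whose slit is vertical.

\step{Closing up the torus}
Choose rotated copies $Y_n\to Y$ in which the vertical direction is periodic, with periods tending to infinity. Glue $Y_n$ to $Y'$ along a \emph{vertical} slit of the same length as before. The surfaces $S_n=Y_n\#Y'$ converge to $S_\infty$. For large $n$, put $T_n=T_{S_n}$ and let $U_n$ and $V_n$ be the traces of $Y_n$ and $Y'$ on $\Gamma$. These sets are invariant, and $0<|V_n|<\varepsilon$.

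The slit of $Y_n$ lies in a closed vertical leaf. The complement of that leaf is one cylinder, whose width tends to $0$. The arcs in which $\Gamma$ crosses this cylinder are the cells. Each closed leaf of the cylinder meets each cell once, which proves (b).

The set $\partial U_n$ is the intersection of $\Gamma$ with the two saddle connections. These are the two incoming separatrices of the upper end of the slit, and $Y_n$ lies to the left of one and to the right of the other. Their last crossings with $\Gamma$ are the only $a_i$ in $\partial U_n$, which proves (c). Finally, the points of $\partial U_n\cup\{a_i\}$ converge to the corresponding points for $S_\infty$, and distinct points have distinct limits. This proves (a).
\end{proof}

\begin{lemma}\label{lem:dense}
Let $T_0\in\cE$ have no connection and let $\xi>0$. If $T\in\cE$ is close enough to $T_0$, then every non-empty $T$-invariant set is $\xi$-dense in $\T$.
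\end{lemma}

\begin{proof}
Otherwise there are $T_n\to T_0$ and $x_n\to x$ such that the $T_n$-orbit of $x_n$ is not $\xi$-dense. As $T_0$ has no connection, either the forward $T_0$-orbit of $x$ avoids the discontinuities of $T_0$, or its backward orbit avoids those of $T_0^{-1}$. This half-orbit is dense \cite{Ke}. Each finite piece of it is the limit of the corresponding piece of the $T_n$-orbit of $x_n$, a contradiction.
\end{proof}

\subsection{Choice of the marked points}

\begin{proof}[Proof of Proposition C]
Take $(T_0,\bz^0)\in\cO$ without connection, and a compact neighborhood $\mathcal K\subset\cO$ of it. On $\mathcal K$ the coefficients are bounded above and away from zero. Apply Lemma \ref{lem:slit} with a small $\varepsilon<1/m$. By Lemma \ref{lem:dense}, for each $j$ there is a component $K_j$ of $V_n$ close to $z_j^0$, and its length is less than $\varepsilon$. If $\varepsilon$ is small enough, $(T_n,\bz)\in\mathcal K$ whenever $z_j\in\overline{K_j}$ for all $j$.

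For $j\ge2$ let $z_j$ be the midpoint of $K_j$. Let $z_1$ vary in $\overline{K_1}=[z^-,z^+]$. Then no cell contains a point of $\Sigma$ in its interior. We drop the index $n$. Constants in $O(\cdot)$ depend on $\rho$ and $\mathcal K$, but not on $n$.

\step{Cancellation of the shear}
Let $x_0$ be the midpoint of a cell. Its orbit consists of the midpoints of all the cells. We have
\[
\Theta(z_1):=w\,S_r\ell'(x_0)=\sum_{z\in\Sigma}\big(C_z^-H^-(z)-C_z^+H^+(z)\big),\qquad
H^\pm(z)=\sum_{i<r}\frac{w}{\{\pm(T^ix_0-z)\}}.
\]
The function $\Theta$ is continuous on $[z^-,z^+]$.

Since $rw\le1$, the midpoints at distance at least $\rho/2$ from $z$ contribute $O(1)$ to $H^\pm(z)$. If the arc of length $\rho/2$ to the right of $z$ lies in $V$, then $H^+(z)=O(1)$. If it lies in $U$, the midpoints on it are the points $z+(l+\frac12)w$, so $H^+(z)=\log(1/w)+O(1)$. The same holds for $H^-$ on the left of $z$.

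It follows that the points $z_j$ with $j\ge2$ contribute $O(1)$ to $\Theta$. So does each $a_i\notin\partial U$, since its two coefficients are equal. The two points in (c) contribute $C_a^+\log(1/w)+O(1)$ and $-C_a^+\log(1/w)+O(1)$, because the four coefficients of their pair are equal. Only $z_1$ remains. At $z^-$ the set $U$ is on the left and $V$ on the right, and at $z^+$ it is the other way round. Hence
\[
\Theta(z^-)=C_{z_1}^-\log(1/w)+O(1),\qquad \Theta(z^+)=-C_{z_1}^+\log(1/w)+O(1).
\]
Take $n$ so large that $w<1/m$ and $\Theta(z^-)>0>\Theta(z^+)$. Then we can choose $z_1$ with
\begin{equation}\label{eq:zero}
S_r\ell'(x_0)=0 .
\end{equation}

\step{Conditions G1 and G2}
We have $rw=|U|>1-1/m$, and G1 holds because the cell is periodic. Let $x=x_0+\xi w$ with $|\xi|<\frac12$. For each $z\in\Sigma$ and each sign, the numbers $\{\pm(T^ix-z)\}$, $i<r$, are at least $(\frac12-|\xi|)w$ and at least $w$ apart. Therefore
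\[
0\le S_r\ell''(x)\le\frac{\Lambda}{2w^2}\sum_{l\ge0}\frac1{(l+\frac12-|\xi|)^2}\le\frac{\Lambda}{w^2(\frac12-|\xi|)^2}.
\]
Integrating twice and using \eqref{eq:zero}, we get
\[
|S_r\ell(x)-S_r\ell(x_0)|\le-\Lambda\log(1-2|\xi|).
\]
Since $x$ has period $r$, we have $S_r\ell(T^ix)=S_r\ell(x)$ for all $i$. This proves G2.
\end{proof}

\section{Ergodic sums over rotations}

From now on $Tx=x+\alpha$ with $\alpha$ irrational. Rescaling time and reflecting the circle if necessary, we assume that $\int f=1$ and $\sigma>0$.

\subsection{Continued fractions and notation}\label{sec:not}

Let $p_n/q_n$ be the convergents of $\alpha$, so that $1/(2q_{n+1})<|q_n\alpha-p_n|<1/q_{n+1}$. The Denjoy--Koksma inequality states that $|S_{q_n}\psi-q_n\int\psi|\le\Var\psi$ for every function $\psi$ of bounded variation.

The time $t$ runs through a sequence tending to infinity, and all limits are taken along it. We write $Y=o_\mu(a)$ if $Y/a\to0$ in measure, and $Y=O_\mu(a)$ if the laws of $Y/a$ are tight. \emph{With high probability} means outside a set whose measure tends to $0$.

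For $p=(x,u)\in X^f$, write $\varphi_tp=(y,v)$. Then $y=x+N\alpha$ for an integer $N=N(p)$ with $S_Nf(x)=t+u-v$. By the ergodic theorem $N=t(1+o_\mu(1))$; in particular $N\le2t$ with high probability. Both $x$ and $y$ have law $f\,dx$. So an estimate that holds in Lebesgue measure on $\T$ may be evaluated at either point. We put
\[
\Delta_s(p)=S_Nf(x+s)-S_Nf(x),\qquad A(p)=S_N\ell'(x).
\]

Let $K=2\Lambda/\sigma\ge4$, and define $n$ by $Kq_n\le t<Kq_{n+1}$. Set
\[
q=q_n,\qquad \delta=q\alpha-p_n,\qquad \lambda=\log\frac1{q|\delta|}>0 .
\]
Note that $t|\delta|<K$. Passing to a subsequence, we assume that
\begin{equation}\label{eq:limits}
t\delta\to\epsilon\in[-K,K],\qquad \lambda/\log q\to\gamma\in[0,\infty].
\end{equation}

Let $\cross(x)$ be the number of integers between $qx$ and $qx+t\delta$, and define
\[
\kappa(x)=\sum_{z\in\Sigma}\sigma_z\cross(x-z).
\]
The function $\kappa$ has $O(q)$ jumps and takes its values in a finite set that does not depend on $t$. Since $(N-t)\delta=o_\mu(1)$, with high probability $\cross(x)$ is also the number of integers between $qx$ and $qx+N\delta$. The same holds at each $x-z$.

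\subsection{Two elementary estimates}

Put $\osc_\rho(x)=\sup_{|s|\le\rho}|f(x+s)-f(x)|$.

\begin{lemma}\label{lem:osc}
Let $\rho\to0$ and $R\rho\log(1/\rho)\to0$. For any $R$ points $w_l\in\T$,
\[
\sum_l\osc_\rho(x+w_l)=O_\mu\big(R\rho\log(1/\rho)\big).
\]
\end{lemma}

\begin{proof}
The oscillation of $b$ has integral at most $2\rho\Var b$. The oscillation of $\ell$ is $O(\rho/\operatorname{dist}(x,\Sigma))$ when $\operatorname{dist}(x,\Sigma)>2\rho$. Hence $\int\min(1,\osc_\rho)=O(\rho\log(1/\rho))$, and Markov's inequality applies.
\end{proof}

\begin{lemma}\label{lem:lin}
We have $A=O_\mu(t\log t)$. If $\zeta\to0$, then $\Delta_s-sA\to0$ in measure, uniformly in $|s|\le\zeta/t$.
\end{lemma}

\begin{proof}
Let $d_j(x)=\operatorname{dist}(x+j\alpha,\Sigma)$, and let $E_\xi$ be the set where $d_j\ge\xi/t$ for all $0\le j<2t$. Then $|E_\xi|=1-O(\xi)$ and
\[
\int_{E_\xi}\sum_{j<2t}d_j^{-1}=O\big(t\log(t/\xi)\big),\qquad \int_{E_\xi}\sum_{j<2t}d_j^{-2}=O(t^2/\xi).
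\]
The first bound, with $\xi=1/\log t$, gives the estimate for $A$. By the second, with $\xi=\sqrt\zeta$, the Taylor remainder of $S_N\ell$ is dominated on $E_\xi$ by a function of integral $O(\zeta^{3/2})$. The contribution of $b$ is at most $\sum_{j<2t}|b(x+s+j\alpha)-b(x+j\alpha)|$, which has integral $O(\zeta\Var b)$.
\end{proof}

\subsection{The shear}

\begin{proposition}\label{prop:shear}
We have
\[
A=(1+\vartheta)\,\sigma t\log q+\kappa(x)\frac{\lambda}{|\delta|}+O_\mu(t),\qquad\text{where }|\vartheta|\le\tfrac14+o_\mu(1).
\]
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{eq:one}
\sum_{j<N}\frac1{\{x+j\alpha\}}=N\log q+\vartheta'q\log q+\cross(x)\frac\lambda{|\delta|}+O_\mu(t),\qquad|\vartheta'|\le1.
\end{equation}
By reflection, the same formula then holds for $\sum_{j<N}1/\{-x-j\alpha\}$, with the same $\cross(x)$. Apply these formulas at the points $x-z$ and sum them with the coefficients $-C_z^+$ and $C_z^-$. This gives the proposition, because $\frac\Lambda2q\le\frac14\sigma t$.

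\step{The points outside $[0,1/q)$}
The function $\psi(x)=\{x\}^{-1}\mathbf 1_{\{x\}\ge1/q}$ is non-negative, has integral $\log q$, and has variation at most $2q$. So $S_N\psi$ lies between the sums over $\lfloor N/q\rfloor$ and $\lceil N/q\rceil$ blocks of length $q$. By Denjoy--Koksma,
\[
|S_N\psi-N\log q|\le q\log q+2(N+q).
\]

\step{The points inside $[0,1/q)$}
Lift $x$ to $\R$. With high probability the segment from $qx$ to $qx+N\delta$ meets at most $2K+2$ intervals $[i,i+1)$, $i\in\Z$. Fix one of them, and let $i+\xi$ and $i+\xi'$ be the left and right ends of the piece of the segment inside it. If $qx+j\delta\in[i,i+1)$, then
\[
x+j\alpha=\frac{i+jp_n}q+\frac{\{qx+j\delta\}}q .
\]
This point lies in $[0,1/q)$ modulo $1$ exactly when $i+jp_n\equiv0\pmod q$, that is, for one residue class of $j$. The corresponding points are those of a coset of $\delta\Z$ lying between $\xi/q$ and $\xi'/q$.

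Note that $qx+N\delta\equiv qy\pmod 1$, and that $1/\{qx\}$ and $1/\{qy\}$ are $O_\mu(1)$. If $i$ does not lie on the segment, then $\xi$ is $\{qx\}$ or $\{qy\}$. The piece then contributes at most $(N/q+1)q/\xi=O_\mu(t)$.

If $i$ lies on the segment, then $\xi=0$ and $\xi'$ is $1$, $\{qx\}$ or $\{qy\}$. The point of the progression closest to $0$ contributes $O_\mu(t)$, since $1/\min_{j<2t}\{x+j\alpha\}=O_\mu(t)$. The other points contribute
\[
\frac1{|\delta|}\Big(\log\Big(1+\frac{\xi'}{q|\delta|}\Big)+O(1)\Big)=\frac{\lambda+O_\mu(1)}{|\delta|}.
\]
With high probability there are exactly $\cross(x)$ pieces of this kind. If $\epsilon\ne0$, then $1/|\delta|=O(t)$. If $\epsilon=0$, then with high probability there are no such pieces. In both cases \eqref{eq:one} follows.
\end{proof}

\subsection{The staircase}

The two main terms in Proposition \ref{prop:shear} can cancel only if
\begin{equation}\label{eq:res}
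\epsilon\neq0\qquad\text{and}\qquad0<\gamma<\infty .
\end{equation}
In this case we compare Birkhoff sums at points that differ by multiples of $\delta$.

\begin{proposition}\label{prop:stair}
Assume \eqref{eq:res}. There are $1/q$-periodic functions $h$ on $\T$ such that:
\begin{enumerate}
\item[(a)] $\Delta_{j\delta}=j\,h(y)+o_\mu(1)$ for every choice of integers $1\le j\le\log q$;
\item[(b)] $\sgn(\delta)\,h(y)=\big(\sigma|\epsilon|-\kappa(x)+o_\mu(1)\big)\log q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $t$ and $1/|\delta|$ are $q^{1+\gamma+o(1)}$. Define
\[
\Phi(x)=\sum_{l<q}f(x+l/q),\qquad h(y)=\Phi(y)-\Phi(y-t\delta/q).
\]
Both functions are $1/q$-periodic.

\step{The number of returns}
Let $f_1$ be obtained from $f$ by replacing $L$ with $\min(L,\log q)$. Then $f-f_1\ge0$ has integral $O(1/q)$, so $S_N(f-f_1)=O_\mu(t/q)$. The variation and the supremum norm of $f_1$ are $O(\log q)$. Denjoy--Koksma therefore gives $S_Nf(x)-N=O_\mu((t/q+q)\log q)$. Since $S_Nf(x)=t+O_\mu(1)$, there is $c>0$ such that $N-t=O_\mu(tq^{-2c})$.

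By periodicity, $\Phi(y-t\delta/q)=\Phi(x+(N-t)\delta/q)$. With high probability $|(N-t)\delta/q|\le q^{-1-c}$. Lemma \ref{lem:osc} now gives
\begin{equation}\label{eq:h}
h(y)=\Phi(y)-\Phi(x)+O_\mu(q^{-c}\log q).
\end{equation}

\step{Proof of (a)}
Since $i\alpha=ip_n/q+i\delta/q$, Lemma \ref{lem:osc} yields
\[
|S_{jq}f(x)-j\Phi(x)|\le\sum_{i<jq}\osc_{j|\delta|}(x+ip_n/q)=O_\mu\big(j^2q|\delta|\log q\big)=o_\mu(1).
\]
The same holds at $y$. As $j\delta\equiv jq\alpha\pmod1$, the cocycle identity gives $\Delta_{j\delta}=S_{jq}f(y)-S_{jq}f(x)$. Now (a) follows from \eqref{eq:h}.

\step{Proof of (b)}
With $\theta=\{qx\}$, and with constants that depend on $q$ but not on $x$,
\[
\sum_{l<q}L(x+l/q)=\mathrm{const}-\log\theta-\sum_{l=1}^{q-1}\log(1+\theta/l)=\mathrm{const}-\theta\log q+O_\mu(1).
\]
For $L(-x)$ the same holds with $1-\theta$ in place of $\theta$. The contribution of $b$ to $\Phi$ is within $\Var b$ of $q\int b$. Hence
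\[
\Phi(x)=\mathrm{const}+\log q\sum_z\sigma_z\{q(x-z)\}+O_\mu(1).
\]
With high probability $\{q(y-z)\}-\{q(x-z)\}=N\delta-\sgn(\delta)\cross(x-z)$. Since $N\delta=\epsilon+o_\mu(1)$, (b) follows from \eqref{eq:h}.
\end{proof}

\section{Proof of Theorem B}

Fix test functions $F,G$ with $\int F\,d\mu=0$. For $B\subset\T$ put
\[
\Cor(B)=\int F(\varphi_tp)\,G(p)\,\mathbf 1_B(x)\,d\mu(p).
\]
It suffices to show that every sequence $t\to\infty$ has a subsequence along which $\Cor(\T)\to0$. So we may use the notation of Section \ref{sec:not} and assume \eqref{eq:limits}. We split the circle into
\[
B^+=\{\kappa\ge0\},\qquad B^-=\{\kappa<0\}.
\]
Each of these sets is a union of $O(q)$ arcs.

\subsection{Averaging over horizontal shifts}

Let $R\ge1$, $\rho\to0$ and $R\rho\log(1/\rho)\to0$. By \eqref{eq:unfold}, for $|s|\le\rho$ and $|r|\le R$,
\[
|F[y+s,r]-F[y,r]|\le2\operatorname{Lip}(F)\Big(\rho+\sum_{|j|\le1+R/\inf f}\osc_\rho(y+j\alpha)\Big).
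\]
So Lemma \ref{lem:osc} gives
\begin{equation}\label{eq:cont}
\sup_{|s|\le\rho,\ |r|\le R}|F[y+s,r]-F[y,r]|=o_\mu(1).
\end{equation}

\begin{lemma}\label{lem:av}
Let $R,\rho$ be as above, with $q\rho\to0$, and let $\nu$ be a probability measure on $[-\rho,\rho]$. Suppose that $|\Delta_s(p)|\le R/2$ with high probability for $\mu\times\nu$, and that $R\to\infty$. Then for $B=B^\pm$,
\[
\Cor(B)=\int G(p)\mathbf 1_B(x)\int F\big(\varphi_{-\Delta_s(p)}\varphi_tp\big)\,d\nu(s)\,d\mu(p)+o(1).
\]
\end{lemma}

\begin{proof}
Write $\Cor(B)=\int_{\T\times\R}F[x,u+t]\,G(x,u)\mathbf 1_B(x)\,dx\,du$ and substitute $x+s$ for $x$. The function $G\mathbf 1_B$ changes by $O(q\rho)$ in $L^1$. Moreover
\[
[x+s,u+t]=[y+s,\,u+t-S_Nf(x+s)]=[y+s,\,v-\Delta_s(p)].
\]
Integrate with respect to $\nu$. With high probability $|v-\Delta_s|\le R$, so by \eqref{eq:cont} we may replace $F[y+s,v-\Delta_s]$ by $F[y,v-\Delta_s]$.
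\end{proof}

\subsection{Non-resonant times}

Call a sequence of times $\tau\to\infty$ \emph{resonant} if there are indices $i$ and a constant $c>0$ such that $\tau\asymp q_{i+1}$ and $q_i\le q_{i+1}^{1-c}$. Here $\asymp$ means that the ratio is bounded above and away from zero. If \eqref{eq:res} holds, then the sequence $t$ is resonant.

\begin{propD}
We always have $\Cor(B^+)\to0$. If \eqref{eq:res} fails, then also $\Cor(B^-)\to0$. In particular, $\langle F\circ\varphi_\tau,G\rangle\to0$ along every sequence $\tau\to\infty$ that has no resonant subsequence.
\end{propD}

\begin{proof}
By Proposition \ref{prop:shear}, $|A|/t\to\infty$ in measure on $\{x\in B^+\}$. If $\epsilon=0$, then $|B^-|\to0$ and there is nothing more to check on $B^-$. If $\epsilon\ne0$ and $\gamma=0$, the first term in Proposition \ref{prop:shear} dominates on $B^-$. If $\epsilon\neq0$ and $\gamma=\infty$, the second term dominates there, since $\kappa$ is bounded away from $0$ on $B^-$.

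It is therefore enough to show that $\Cor(B)\to0$ when $B=B^\pm$ and $|A|/t\to\infty$ in measure on $\{x\in B\}$. Choose $\zeta\to0$ so slowly that $a(p)=\zeta A(p)/t$ still satisfies $|a|\to\infty$ in measure on this set. Apply Lemma \ref{lem:av} with $\nu$ uniform on $[0,\zeta/t]$ and $R=\log^2t$. By Lemma \ref{lem:lin} and the uniform continuity of $F$ along orbits, the inner integral equals
\[
\frac1{a(p)}\int_0^{a(p)}F(\varphi_{-r}\varphi_tp)\,dr+o_\mu(1).
\]
Put $F^*_{a_0}=\sup_{|a|\ge a_0}\big|\frac1a\int_0^aF\circ\varphi_{-r}\,dr\big|$. Since $\varphi_t$ preserves $\mu$, we get
\[
\limsup|\Cor(B)|\le\|G\|_\infty\|F^*_{a_0}\|_1\qquad\text{for every }a_0 .
\]
The flow is ergodic and $F$ is bounded with mean zero. So $\|F^*_{a_0}\|_1\to0$ as $a_0\to\infty$, by Birkhoff's theorem.
\end{proof}

\subsection{Resonant times}

It remains to prove that $\Cor(B^-)\to0$, along a subsequence, when \eqref{eq:res} holds. Since $\kappa<0$ on $B^-$, Proposition \ref{prop:stair}(b) gives constants $0<c_1<c_2$ such that, with high probability,
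\[
x\in B^-\quad\Longrightarrow\quad h(y)\in\mathcal T:=\{\tau:\ c_1\log q\le|\tau|\le c_2\log q\}.
\]

\step{A non-resonant multiple of the step}
After passing to a subsequence, there are integers $1\le Q\le\log\log q$ such that no sequence $\tau\asymp Q\log q$ has a resonant subsequence.

Indeed, if $\min_i|\log(q_i/\log q)|\to\infty$, take $Q=1$. Otherwise, along a subsequence there are denominators $\tilde q\asymp\log q$ of $\alpha$, and we take $Q=\lfloor\log\log q\rfloor$. A sequence $\tau\asymp Q\log q$ then satisfies $\tilde q=o(\tau)$ and $\tilde q=\tau^{1-o(1)}$. If a subsequence of it were resonant, $\tilde q$ would lie strictly between two consecutive denominators $q_i$ and $q_{i+1}$, which is impossible.

\step{Averaging over the steps}
Fix an integer $J\ge1$. For $\tau\in\R$ define a function on $X^f$ by
\[
W_\tau=\mathbf 1_{\mathcal T}(\tau)\,\Big|\frac1J\sum_{j=1}^JF\circ\varphi_{-jQ\tau}\Big| .
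\]
For $1\le j<J$, Proposition D and the choice of $Q$ give
\[
\sup_{\tau\in\mathcal T}|\langle F\circ\varphi_{jQ\tau},F\rangle|\to0 .
\]
Expanding the square of the $L^2$ norm of $W_\tau$, we obtain
\begin{equation}\label{eq:BH}
\sup_\tau\|W_\tau\|_1\le\|F\|_2/\sqrt J+o(1).
\end{equation}

Apply Lemma \ref{lem:av} with $\nu$ uniform on $\{jQ\delta:1\le j\le J\}$, $\rho=JQ|\delta|$ and $R=\log^2q$. Its hypotheses hold by Proposition \ref{prop:stair} and because $q|\delta|=q^{-\gamma+o(1)}$. Using Proposition \ref{prop:stair}(a) and the invariance of $\mu$, we get
\begin{equation}\label{eq:Z}
|\Cor(B^-)|\le\|G\|_\infty Z+o(1),\qquad Z=\int W_{h(y)}(y,v)\,d\mu(y,v).
\end{equation}

\step{Decoupling the step from the point}
The step $h(y)$ depends on $y$, so \eqref{eq:BH} does not apply directly. However, $h$ is $1/q$-periodic, while $W_\tau$ is almost constant at scale $1/q$.

Let $0\le s\le1/q$ and substitute $y+s$ for $y$ in $Z$. The domain $X^f$ changes by a set of measure $\|f(\cdot+s)-f\|_1=o(1)$. By \eqref{eq:cont} with $\rho=1/q$ and $R=\log^2q$,
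\[
\sup_{\tau\in\R,\ 0\le s\le1/q}\big|W_\tau[y+s,v]-W_\tau[y,v]\big|=o_\mu(1).
\]
Therefore $Z=\int W_{h(y+s)}(y,v)\,d\mu+o(1)$, uniformly in $s$. Average this over $s\in[0,1/q]$. By periodicity, the law of $h(y+s)$ does not depend on $y$. So \eqref{eq:BH} gives
\[
Z=q\int_0^{1/q}\|W_{h(s)}\|_1\,ds+o(1)\le\|F\|_2/\sqrt J+o(1).
\]
By \eqref{eq:Z}, $\limsup|\Cor(B^-)|\le\|G\|_\infty\|F\|_2/\sqrt J$. Since $J$ is arbitrary, $\Cor(B^-)\to0$. Together with Proposition D, this proves Theorem B. \qed

\end{document}
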